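# The radiation of the φ⁴ kink forms solitons: failure of the expected dispersive estimate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Small, localized, odd perturbations of the φ⁴ kink are known to disperse up to time $\varepsilon^{-4+}$, where $\varepsilon$ is the size of the data. Whether such estimates hold for all time has been open. We prove that they do not. At time $\varepsilon^{-4}$, the radiation emitted by the internal mode converges to a large solution of the focusing cubic Schrödinger equation. Its initial value is explicit and has infinitely many Zakharov–Shabat eigenvalues. These persist under the φ⁴ flow and keep the amplitude at size $\varepsilon^2$ until time $\varepsilon^{-5+}$. Hence no bound $\|u(t)\|_\infty\le Ct^{-\gamma}$ with $\gamma>2/5$ holds uniformly for small data, however smooth and localized.

## 1. Introduction

After a rescaling, the φ⁴ equation is $\phi_{tt}-\phi_{xx}=2\phi(1-\phi^2)$, with kink $K=\tanh x$. The perturbation $u=\phi-K$ solves
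$$u_{tt}+Lu=N(u):=-6Ku^2-2u^3,\qquad L=-\partial_x^2+4-V,\quad V=6\operatorname{sech}^2x. \tag{1.1}$$
On odd functions, $L$ has continuous spectrum $[4,\infty)$ and one eigenvalue $\lambda^2=3$. Its eigenfunction is the internal mode $Y=\operatorname{sech}x\tanh x$. Let $P$ be the orthogonal projection onto $Y^\perp$, and write
$$u=aY+v,\qquad v=Pu,\qquad A=e^{i\lambda t}(a+i\dot a/\lambda).$$
The dispersion relation is $\omega(\xi)=\sqrt{4+\xi^2}$. The internal mode radiates at frequency $\Omega=2\lambda$, wave number $k=\sqrt8$ and group velocity $c=k/\Omega$.

### Previous results

Kowalczyk, Martel and Muñoz [KMM] proved that small odd perturbations decay on compact sets. The best result on the whole line is due to Delort and Masmoudi [DM]. For smooth localized odd data of size $\varepsilon$, and $0<\theta'<1/2$, they proved
$$\|v(t)\|_\infty\le Ct^{-1/2}(\varepsilon^2\sqrt t)^{\theta'}\qquad\text{for }1\le t\le\varepsilon^{-4+\delta}. \tag{1.2}$$

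Decay for all time, at essentially the linear rate $t^{-1/2}$, is known in two other settings:

- certain kink problems without an internal mode [GP, LS, CL];
- models with an internal mode in which the long-range quadratic and cubic terms are absent [KK, CDKP].

The strongest result of the second kind, by Chen, Diebou, Kairzhan and Pusateri [CDKP], allows a quartic term and gives $\|v(t)\|_\infty\lesssim\langle t\rangle^{-1/2+\delta}$ uniformly for small data. They single out the corresponding question for φ⁴ as open. The recent theorem of Chen, Li and Yang [CLY] on moving kinks concerns local decay.

### Results

Fix real odd $(u_0,u_1)\in H^1\times L^2$, not both orthogonal to $Y$. An example is $(Y,0)$. Let $u$ solve (1.1) with data $\varepsilon(u_0,u_1)$, so that $A(0)=\varepsilon A_0$ with $A_0\ne0$.

**Theorem 1.** *Let $0<\delta<1$. There are $c_0,C>0$ such that, for all sufficiently small $\varepsilon$ and every $t\in[\varepsilon^{-4},\varepsilon^{-5+\delta}]$,*
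$$\sup\big\{|u(t',x)|:\ t\le t'\le t+1,\ |x-ct|\le t/10\big\}\ \ge\ c_0\varepsilon^2. \tag{1.3}$$
*The size $\varepsilon^2$ is sharp: $\big(\varepsilon^4\int_t^{t+\varepsilon^{-4}}\|v\|_\infty^4\big)^{1/4}\le C\varepsilon^2$ for all $t\ge0$.*

In the region of (1.3), $aY$ is exponentially small, so the lower bound also holds for $v$. Taking $t=\varepsilon^{-5+\delta}$, and then $t$ a large multiple of $\varepsilon^{-4}$, gives the following.

**Corollary 2.**

1. *For every $\gamma>2/5$ and $\delta'>0$, and all small $\varepsilon$,*
$$\sup_{t\ge1}t^\gamma\|v(t)\|_\infty\ge\varepsilon^{-(5\gamma-2)+\delta'},$$
*and likewise for $u$. Thus no estimate $\|u(t)\|_\infty\le Ct^{-\gamma}$ holds on a neighbourhood of $0$ in any normed space of odd data containing $(Y,0)$. In particular, the φ⁴ analogue of the decay theorem of [CDKP] is false.*
2. *The exponent $4$ of Delort and Masmoudi is optimal. The bound in (1.2) fails on $[1,T_\varepsilon]$ whenever $\varepsilon^4T_\varepsilon\to\infty$.*

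The next theorem describes what happens instead. Write $D=-i\partial$ and $\omega=\omega(D)$.

**Theorem 3.** *There are constants*
$$\Lambda^2=\frac{\sinh^2(\pi\sqrt2)}{6\pi^2}\approx30.51,\qquad \kappa\in(0,29),$$
*independent of the data, and data-dependent constants $X_*>0$, $\vartheta\in\mathbb R$, such that the following holds for*
$$Q_0(X)=\Lambda e^{i\vartheta}(X_*-X)^{-1+i\kappa}\,\mathbf 1_{X<0}. \tag{1.4}$$

(a) *Let $Q$ be the global $L^2$ solution [Ts] of $iQ_\tau+Q_{XX}+2|Q|^2Q=0$ with $Q(0)=Q_0$. Set $t=6\Omega\varepsilon^{-4}\tau$ and $x=ct+\varepsilon^{-2}X$. For each $\tau>0$, as $\varepsilon\to0$,*
$$3\varepsilon^{-2}e^{-i(kx-\Omega t)}(v+i\omega^{-1}v_t)(t,x)\rightharpoonup Q(\tau,X)\quad\text{weakly in }L^2_X.$$

(b) *The Zakharov–Shabat operator with potential $Q_0$ has infinitely many eigenvalues in the upper half-plane. That is, $Q$ contains infinitely many solitons in the sense of inverse scattering.*

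(c) *Each of these eigenvalues persists under the φ⁴ flow up to time $\varepsilon^{-5+\delta}$, in the precise sense of Proposition 6.1.*

These results rule out estimates that are uniform for small data. They do not determine the behaviour of one fixed solution as $t\to\infty$, and the exponent $5$ is probably not optimal. Formal asymptotics [SK] suggest that the breathers corresponding to these solitons live exponentially long.

### Method

The internal mode emits a wave packet of height $\varepsilon^2$ and length $\varepsilon^{-2}$. This is exactly the scaling of cubic NLS, in which the packet is not small. We compute it by the method of Soffer and Weinstein [SW]; the damping law for φ⁴ was derived formally in [MM, BO]. The quadratic terms are removed by Shatah's normal form [Sh].

The usual justification of NLS [Ka] rests on Gronwall's inequality, which loses exponentially in $\varepsilon^4t$. To go polynomially further, we prove that the transmission coefficient is almost conserved. This combines the idea of soliton perturbation theory [KN], the use of the transmission coefficient for $L^2$ potentials [KT, KVZ], and bilinear estimates in the spirit of [IT].

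**Notation.** We write $\hat f(\xi)=\int e^{-ix\xi}f$, $\langle f,g\rangle=\int fg$ and $\mathcal E=H^1\times L^2$. Constants may depend on $(u_0,u_1)$ and $\delta$, and $o(\cdot)$ refers to $\varepsilon\to0$. A *block* is an interval $I\subset[0,\infty)$ with $|I|\le\varepsilon^{-4}$. We set
$$T_0=\varepsilon^{-4+\delta/4},\qquad T_1=\varepsilon^{-5+\delta}.$$

## 2. Normal form and spacetime bounds

Our one nonlinear input is [KMM, Proposition 3.1 and Theorem 1.2]. The weight used in that paper is $\operatorname{sech}(x/2)$ in our scaling. These results say that $u$ is global and that
$$\sup_t\|(u,u_t)\|_{\mathcal E}+\|\ell\|_{L^2(0,\infty)}\lesssim\varepsilon,\qquad \ell(t):=|A|^2+\big\|e^{-|x|/4}(|v|+|v_x|+|v_t|)\big\|_2. \tag{2.1}$$

Put $\theta=-6P(KY^2)$. Projecting (1.1) gives
$$v_{tt}+\omega^2v=N(v)+F,\qquad F=Vv+a^2\theta+F_1,$$
where $F_1=P[N(u)-N(v)+6a^2KY^2]-\frac32\langle N(v),Y\rangle Y$. Every term of $F_1$ contains a factor $Y$. Hence $\|\langle x\rangle^2F_1\|_2\lesssim\varepsilon\ell$ and $\|\langle x\rangle^2F\|_2\lesssim\ell$.

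Let $B$ be the bilinear multiplier with symbol $b(\xi,\eta)=(3+\xi^2+\xi\eta+\eta^2)^{-1}$. Let
$$B_1(f,g)=\partial_xB(f_x,g)-2B(f,g),$$
which has symbol $-(\xi^2+\xi\eta+2)b$.

The kernel of $B$ is a two-dimensional Bessel potential in linear coordinates. It and its gradient are $O(|y|^{-1/3}|z|^{-2/3}e^{-(|y|+|z|)/2})$, and the factor in $y$ lies in $L^1\cap L^2$. Young's inequality therefore gives
$$\|B(f,g)\|_{H^1}\lesssim\|f\|_2\|g\|_\infty,\qquad \|wB(f,g)\|_{H^1}\lesssim\|f\|_2\|wg\|_2 \tag{2.2}$$
for $w=1$, $\langle x\rangle^2$ or $e^{-|x|/4}$.

Define
$$\mathcal N_0=\tfrac34\big[B(v_t,v_t)+B(v_x,v_x)+2B(v,v)\big],\qquad \mathcal N_1=\tfrac32B_1(v,v_t).$$
With $g=N(v)+F$, we have
$$\partial_t\mathcal N_0=\mathcal N_1+\tfrac32B(v_t,g),\qquad \partial_t\mathcal N_1+\omega^2\mathcal N_0=6v^2+\tfrac32B_1(v,g).$$
The first identity follows directly from the symbols. In the second, the $(v_t,v_t)$ terms cancel after symmetrization. The $(v,v)$ terms give $6v^2$ because
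$$(\xi^2+\xi\eta+2)(4+\eta^2)+(\eta^2+\xi\eta+2)(4+\xi^2)+(4+(\xi+\eta)^2)(2-\xi\eta)=8/b.$$

The functions $\tilde v_0=v+K\mathcal N_0$ and $\tilde v_1=v_t+K\mathcal N_1$ are odd, and
$$\partial_t(\tilde v_0,\tilde v_1)=(\tilde v_1,\,-\omega^2\tilde v_0+Vv+a^2\theta)+E_3+E_4+E_{\rm loc}. \tag{2.3}$$
Here, writing $\mathcal M(g)=\frac32K\,(B(v_t,g),B_1(v,g))$,
$$E_3=\mathcal M(-6Kv^2)-(0,2v^3),\qquad E_4=\mathcal M(-2v^3),$$
$$E_{\rm loc}=\mathcal M(F)+(0,\,F_1-K''\mathcal N_0-2K'\partial_x\mathcal N_0).$$
By (2.1) and (2.2),
$$\|E_3\|_{\mathcal E}\lesssim\varepsilon\|v\|_\infty^2,\qquad \|E_4\|_{\mathcal E}\lesssim\varepsilon^2\|v\|_\infty^2,\qquad \|\langle x\rangle^2E_{\rm loc}\|_{\mathcal E}\lesssim\varepsilon\ell. \tag{2.4}$$

Set $W=\tilde v_0+i\omega^{-1}\tilde v_1$ and $\mathcal J(f_0,f_1)=if_0-\omega^{-1}f_1$. Then
$$iW_t=\omega W+\mathcal J(E_3+E_4+E_{\rm loc})-\omega^{-1}(Vv+a^2\theta), \tag{2.5}$$
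$$\|W-(v+i\omega^{-1}v_t)\|_{H^1}\lesssim\varepsilon^2. \tag{2.6}$$

We use the standard Strichartz estimate $\|e^{-it\omega}f\|_{L^4_tL^\infty_x}\lesssim\|f\|_{H^1}$. For odd $f$, Plancherel's theorem in $t$ also gives
$$\int|e^{-it\omega}f(x)|^2dt\lesssim\int_0^\infty\frac{\sin^2(x\xi)}{\omega'(\xi)}|\hat f|^2d\xi\lesssim\langle x\rangle\|f\|_2^2.$$
By duality, for $g$ odd in $x$,
$$\Big\|\int e^{it\omega}g(t)\,dt\Big\|_2\lesssim\|\langle x\rangle^2g\|_{L^2_{t,x}}. \tag{2.7}$$

**Lemma 2.1.** *Let $I$ be a block.*

1. $\|W\|_{L^4(I;L^\infty)}+\|v\|_{L^4(I;L^\infty)}\lesssim\varepsilon$.
2. *Let $2<p<\infty$, and let $T(t)$ be linear operators into a Banach space $\mathcal X$. If $\|T(t)e^{-it\omega}f\|_{L^p(I;\mathcal X)}\le C_T\|f\|_{H^1}$ for all $f$, then $\|T(t)W\|_{L^p(I;\mathcal X)}\lesssim_p C_T\,\varepsilon$.*

*Proof.* Use Duhamel's formula for (2.5) from the left endpoint of $I$. Treat $E_3$ and $E_4$ by Minkowski's inequality. Treat the localized terms by (2.7) and the Christ–Kiselev lemma [CK], which says that an integral operator bounded from $L^2$ to $L^p$, $p>2$, stays bounded when restricted to $t'<t$. This gives
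$$\|T(t)W\|_{L^p(I;\mathcal X)}\lesssim C_T\,\varepsilon\Big(1+\int_I\|v\|_\infty^2\Big).$$
By (2.6) and the Strichartz estimate, $S=\|W\|_{L^4(I;L^\infty)}$ therefore satisfies
$$S\lesssim\varepsilon\big(1+|I|^{1/2}S^2+|I|\varepsilon^4\big).$$
A continuity argument gives $S\lesssim\varepsilon$ when $\varepsilon^4|I|$ is at most a small constant. Subdividing $I$ proves part 1. Then $\int_I\|v\|_\infty^2\lesssim1$, which proves part 2. ∎

Part 1 is the upper bound in Theorem 1. Since $\varepsilon^4T_0\to0$, it also gives
$$\|E_3+E_4\|_{L^1(0,T_0;\mathcal E)}=o(\varepsilon). \tag{2.8}$$

Fix $\Pi\in C_c^\infty(k-1,k+1)$ equal to $1$ near $k$. We define the envelope of the radiation by
$$\Psi=\Pi(D)W,\qquad q(t,y)=3e^{-i(kx-\Omega t)}\Psi(t,x),\qquad y=x-ct.$$
Functions of $(t,x)$ will also be regarded as functions of $(t,y)$.

## 3. The emitted wave packet

Define the weak norm $\|f\|_\flat=\|\varepsilon^2(\varepsilon^2+\partial_y)^{-1}f\|_2\le\|f\|_2$.

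**Proposition 3.1.** *With $Q_0$ as in (1.4), $\ \|q(T_0)-\varepsilon^2Q_0(\varepsilon^2\,\cdot)\|_\flat=o(\varepsilon)$.*

### Step 1: the field near the kink

The Jost solution of $Lf=(4+\xi^2)f$ is
$$f(x,\xi)=e^{i\xi x}\,\frac{1+\xi^2+3i\xi K-3K^2}{(\xi+i)(\xi+2i)}.$$
On odd functions, $L$ is the Dirichlet operator on the half-line. For $\operatorname{Im}\xi\ge0$ its Green function is $\psi(x_<,\xi)f(x_>,\xi)/f(0,\xi)$. The regular solution $\psi$ satisfies the standard bound $|\psi|\lesssim\langle x\rangle\langle\xi\rangle^{-1}e^{x\operatorname{Im}\xi}$.

The denominator $f(0,\xi)=(\xi-i)/(\xi+2i)$ vanishes only at the eigenvalue, which $P$ removes. Let $R(\tau)=(L-\tau^2)^{-1}P$ on odd functions. It follows that $\langle x\rangle^{-2}R(\tau)\langle x\rangle^{-2}$ is norm continuous on $\operatorname{Im}\tau\ge0$, with norm $O(\langle\tau\rangle^{-1})$.

Consider an odd solution of $\partial_t(U_0,U_1)=(U_1,-LU_0)+E+E'$ on $t\ge0$. Then
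$$\|\langle x\rangle^{-2}PU_0\|_{L^2_{t,x}}\lesssim\|U(0)\|_{\mathcal E}+\|E\|_{L^1\mathcal E}+\|\langle x\rangle^2E'\|_{L^2\mathcal E}. \tag{3.1}$$
For $E'$ this is Plancherel's theorem in $t$. For the data and $E$ it is Kato smoothing, since the spectral density $\frac{2\tau}\pi\operatorname{Im}R(\tau)$ of $\sqrt L\,P$ is bounded between the weighted spaces.

Write $o_{\rm loc}(\varepsilon)$ for a function $g$ with $\|e^{-|x|/4}g\|_{L^2([0,T_0]\times\mathbb R)}=o(\varepsilon)$. In (2.3), substitute $Vv=V\tilde v_0-VK\mathcal N_0$. The last term obeys the same bound as $E_{\rm loc}$, and $P\tilde v_0-v=o_{\rm loc}(\varepsilon)$ by (2.2). So (2.8) and (3.1) give
$$v=\varepsilon v_{\rm lin}+v_\theta+o_{\rm loc}(\varepsilon).$$
Here $v_{\rm lin}$ is the linear solution with data $P(u_0,u_1)$. It is independent of $\varepsilon$, and $\langle x\rangle^{-2}v_{\rm lin}\in L^2_{t,x}$. The function $v_\theta$ solves $(\partial_t^2+L)v_\theta=a^2\theta$ with zero data.

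Now $a^2=\frac12|A|^2+\frac12\operatorname{Re}(A^2e^{-i\Omega t})$. Let $\Phi$ be $|A|^2$ or $A^2$, extended by zero to $t<0$. Since $|\dot A|\lesssim\ell$ (see (3.3) below),
$$\|\Phi\|_2\lesssim\varepsilon,\qquad |\Phi(0)|+\|\dot\Phi\|_{L^2(0,\infty)}\lesssim\varepsilon^2.$$
Hence $\|\hat\Phi\|_{L^2(|\tau|>\sqrt\varepsilon)}=o(\varepsilon)$. Plancherel's theorem and the continuity of $R$ now give
$$v=\varepsilon v_{\rm lin}+\tfrac12|A|^2\varphi_0+\tfrac12\operatorname{Re}(A^2e^{-i\Omega t}\varphi_2)+o_{\rm loc}(\varepsilon), \tag{3.2}$$
where $\varphi_0=R(0)\theta$ and $\varphi_2=R(\Omega)\theta$.

### Step 2: the amplitude

We use the elementary integrals
$$\int Y^2=\tfrac23,\qquad\int KY^3=\tfrac\pi{16},\qquad\int Y^4=\tfrac4{35},\qquad\int K^2Y^4=\tfrac4{63}.$$
With $\alpha=9\pi/16$, projecting (1.1) onto $Y$ gives
$$\dot A=\frac i\lambda e^{i\lambda t}\Big(-\alpha a^2-\tfrac{12}{35}a^3+3a\langle\theta,v\rangle\Big)+O(\ell^2),\qquad a=\operatorname{Re}(Ae^{-i\lambda t}). \tag{3.3}$$
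We remove the quadratic term by subtracting from $A$ the expression
$$\frac{\alpha}{4\lambda^2}\Big(A^2e^{-i\lambda t}-2|A|^2e^{i\lambda t}-\tfrac13\bar A^2e^{3i\lambda t}\Big).$$
This creates cubic terms whose non-oscillating part is $\frac{5i\alpha^2}{12\lambda^3}|A|^2A$, and errors $O(\ell^2)$.

Next insert (3.2), and remove the oscillating cubic terms by a cubic correction. The error is $O(|A|^2|\dot A|)=O(\ell^2)$. We obtain $\tilde A=A+O(|A|^2)$ with
$$\dot{\tilde A}=\frac{3i}{8\lambda}\,\zeta\,|\tilde A|^2\tilde A+O(|A|\,e+\ell^2)\quad\text{on }[0,T_0], \tag{3.4}$$
where
$$\zeta=2\langle\varphi_0,\theta\rangle+\langle\varphi_2,\theta\rangle-\frac{12}{35}+\frac{15\pi^2}{128},\qquad e=\varepsilon|\langle\theta,v_{\rm lin}\rangle|+e_1,\quad\|e_1\|_{L^2(0,T_0)}=o(\varepsilon).$$

Step 3 shows that $\operatorname{Im}\zeta>0$. Put $\gamma_*=\frac{\sqrt3}4\operatorname{Im}\zeta$, $\kappa=\operatorname{Re}\zeta/\operatorname{Im}\zeta$, and
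$$\mathcal A(s)=A_0\,(1+\gamma_*|A_0|^2s)^{(-1+i\kappa)/2}.$$
This solves (3.4) without the error term.

Fix $S>0$. Since $\langle\theta,v_{\rm lin}\rangle$ is a fixed function in $L^2_t$,
$$\int_0^{S\varepsilon^{-2}}|A|\,e=o(\varepsilon),\qquad \|e\|_{L^2(S\varepsilon^{-2},T_0)}=o(\varepsilon).$$
By the first bound and Gronwall's inequality, $\varepsilon^{-1}A(\varepsilon^{-2}s)\to\mathcal A(s)$ uniformly on $[0,S]$. Also,
$$\partial_t|\tilde A|^2\le-\tfrac12\gamma_*|\tilde A|^4+C(e^2+\varepsilon\ell^2).$$
Integrating and using the second bound gives
$$\limsup_{\varepsilon\to0}\varepsilon^{-2}\int_{S\varepsilon^{-2}}^{T_0}|A|^4\lesssim|\mathcal A(S)|^2.$$
Letting $S\to\infty$, we conclude that
$$\big\|A^2\mathbf 1_{[0,T_0]}-\varepsilon^2\mathcal A^2(\varepsilon^2\,\cdot)\big\|_{L^2(0,\infty)}=o(\varepsilon). \tag{3.5}$$

### Step 3: the constants

Let $f=f(\cdot,k)$. Then $|f|^2=(81+18K^2+9K^4)/108\le1$. The outgoing Green function on the line is $\frac i{2k}f(x_>)\bar f(x_<)$. Therefore $\varphi_2\sim\varphi_\infty e^{ikx}$ as $x\to+\infty$, and
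$$\operatorname{Im}\zeta=\frac{|\langle f,\theta\rangle|^2}{2k}=2k|\varphi_\infty|^2,\qquad|\langle\varphi_2,\theta\rangle|\le\frac{\|\theta\|_1^2}{2k}. \tag{3.6}$$

Let $J_n=\int e^{ikx}K^n\operatorname{sech}^2x\,dx$. Then $J_0=\pi k/\sinh(\pi\sqrt2)$, and integration by parts gives $(n+2)J_{n+1}=nJ_{n-1}+ikJ_n$. Thus $J_3=0$, $J_4=-\frac35J_0$ and $J_5=-\frac{ik}{10}J_0$. Since $\langle f,Y\rangle=0$,
$$|\langle f,\theta\rangle|=\frac{6\,|9J_3+3ikJ_4-3J_5|}{\sqrt{108}}=\frac{4\sqrt3\,\pi}{\sinh(\pi\sqrt2)},\qquad \operatorname{Im}\zeta=\frac{6\sqrt2\,\pi^2}{\sinh^2(\pi\sqrt2)}=0.04635\ldots$$

For the real part, crude bounds suffice. We have $\theta=-6(KY^2-\frac{3\pi}{32}Y)$, so
$$0\le\langle\varphi_0,\theta\rangle\le\tfrac14\|\theta\|_2^2=9\Big(\frac4{63}-\frac{3\pi^2}{512}\Big)<0.051.$$
Substituting $s=\operatorname{sech}x$ and using Cauchy–Schwarz,
$$\|\theta\|_1^2=\Big(12\int_0^1\Big|s-s^3-\frac{3\pi}{32}\Big|ds\Big)^2\le144\Big(\frac8{105}-\frac{3\pi}{64}+\frac{9\pi^2}{1024}\Big)<2.26.$$
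So $|\langle\varphi_2,\theta\rangle|<0.4$. As $\frac{15\pi^2}{128}-\frac{12}{35}=0.8137\ldots$, we get $0.41<\operatorname{Re}\zeta<1.32$. Hence $0<\kappa<29$.

### Step 4: the far field

By (2.4), (2.5), (2.7) and (2.8),
$$e^{iT_0\omega}W(T_0)=W(0)+i\int_0^{T_0}e^{it\omega}\omega^{-1}(Vv+a^2\theta)\,dt+o_{L^2}(\varepsilon).$$
Insert (3.2) and (3.5), using (2.7) for the errors. Put $\Theta_j=V\varphi_j+\theta$. There are three kinds of terms.

*The data and $v_{\rm lin}$.* These contribute $\varepsilon w_++o_{L^2}(\varepsilon)$ with a fixed $w_+\in L^2$. By dominated convergence in $\xi$, their contribution to $\|q(T_0)\|_\flat$ is $o(\varepsilon)$.

*The terms $\frac12|A|^2\Theta_0$ and $\frac14\bar A^2e^{i\Omega t}\bar\Theta_2$.* These contribute Fourier transforms of fixed $L^2$ functions, evaluated at $\varepsilon^{-2}\omega(\xi)$ and $\varepsilon^{-2}(\omega(\xi)+\Omega)$. Their $L^2$ norm on $\operatorname{supp}\Pi$ is $o(\varepsilon)$.

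*The term $\frac14A^2e^{-i\Omega t}\Theta_2$.* Let $\mathcal G(\nu)=\int_0^\infty e^{i\nu s}\mathcal A^2(s)\,ds$, defined in $L^2$. With $\xi=k+\varepsilon^2\Xi$, this term contributes to $\hat q(T_0,\varepsilon^2\Xi)$ the amount
$$e^{-iT_0(\omega(\xi)-\Omega-c(\xi-k))}\,\frac{3i\,\Pi(\xi)\hat\Theta_2(\xi)}{4\omega(\xi)}\,\mathcal G\Big(\frac{\omega(\xi)-\Omega}{\varepsilon^2}\Big).$$
Since $\varepsilon^4T_0\to0$, this converges in $L^2(d\Xi)$ to $\frac{3i\hat\Theta_2(k)}{4\Omega}\mathcal G(c\Xi)$. To see this, approximate $\mathcal G$ by continuous compactly supported functions.

Finally, $(-\partial_x^2-k^2)\varphi_2=\Theta_2$ gives $\varphi_\infty=i\hat\Theta_2(k)/2k$. So the limit is the Fourier transform of
$$Q_0(X)=\tfrac32\varphi_\infty\,\mathcal A(-X/c)^2\,\mathbf 1_{X<0}.$$
This is (1.4), with $X_*=c/(\gamma_*|A_0|^2)$. By (3.6),
$$\Lambda^2=\frac{9c^2|\varphi_\infty|^2}{4\gamma_*^2}=\frac{\sqrt2}{\operatorname{Im}\zeta}=\frac{\sinh^2(\pi\sqrt2)}{6\pi^2}.\qquad∎$$

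## 4. The Zakharov–Shabat problem

For $r\in L^2$ and $\operatorname{Re}\sigma>0$, consider the Zakharov–Shabat system [ZS] and its adjoint:
$$m_1'=rm_2,\qquad m_2'=-\sigma m_2-\bar rm_1,\qquad m(-\infty)=(1,0),$$
$$n_1'=\bar rn_2,\qquad n_2'=\sigma n_2-rn_1,\qquad n(+\infty)=(1,0).$$
Write $m_2=-(\sigma+\partial)^{-1}(\bar rm_1)$. Volterra iteration gives a unique bounded solution, with $|m_1|\le\exp(\|r\|_2^2/\operatorname{Re}\sigma)$ and $m_2\in H^1$. It is analytic in $\sigma$ and continuous in $r$. The same holds for $n$.

The quantity
$$\Delta(\sigma;r)=n_1m_1+n_2m_2=m_1(+\infty)=n_1(-\infty)$$
is independent of $y$. It is the reciprocal of the transmission coefficient, and it is scale invariant:
$$\Delta(\varepsilon^2\sigma;\varepsilon^2r(\varepsilon^2\cdot))=\Delta(\sigma;r).$$
If $\Delta=0$, then $m$ is a multiple of $e^{-\sigma y}(n_2,-n_1)$. In that case $e^{\sigma y/2}m$ is an $L^2$ eigenfunction, with eigenvalue $i\sigma/2$, of the Zakharov–Shabat operator
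$$i\begin{pmatrix}\partial&-r\\-\bar r&-\partial\end{pmatrix}.$$

Put $g_1=n_1m_2$, $g_2=n_2m_1$ and $h=n_1m_1-n_2m_2$. Direct calculation gives the classical identities
$$g_1'=-\sigma g_1-\bar rh,\quad g_2'=\sigma g_2-rh,\quad h'=2(rg_1+\bar rg_2),\quad h^2+4g_1g_2=\Delta^2. \tag{4.1}$$
Since $h(\pm\infty)=\Delta$, we also have
$$\int(rg_1+\bar rg_2)=0. \tag{4.2}$$

For two potentials $r,r^*$, integrating $(n\cdot m^*)'$ gives
$$\Delta(\sigma;r^*)-\Delta(\sigma;r)=\int\Big(n_1m_2^*\,(r^*-r)-n_2m_1^*\,\overline{(r^*-r)}\Big).$$
Thus $\Delta$ is $C^1$ on $L^2$, with differential $d\Delta[f]=\int(g_1f-g_2\bar f)$.

Suppose that $\|r\|_2,\|r^*\|_2\lesssim\varepsilon$ and that $\varepsilon^{-2}\sigma$ lies in a fixed compact subset of the right half-plane. Then $m,n$ are $O(1)$ in $L^\infty$. In $L^2$, the components $m_2,n_2$ are $O(\varepsilon^{-1})$ and $m',n'$ are $O(\varepsilon)$. Therefore
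$$\|h\|_\infty+\|g_j\|_\infty\lesssim1,\qquad\|g_j\|_2\lesssim\varepsilon^{-1},\qquad\|g_j'\|_2\lesssim\varepsilon, \tag{4.3}$$
$$|\Delta(\sigma;r^*)-\Delta(\sigma;r)|\lesssim\varepsilon^{-1}\|r^*-r\|_\flat. \tag{4.4}$$

**Proof of Theorem 3(b).** Take $r=Q_0$ and put $z=\sigma(X_*-X)$. For $X<0$, eliminating $m_2$ gives
$$z^2\partial_z^2m_1+(1-i\kappa-z)\,z\,\partial_zm_1+\Lambda^2m_1=0.$$
Let $d_\pm=\sqrt{\Lambda^2+\kappa^2/4}\pm\kappa/2$ and $d=d_++d_-$. Then $z^{-id_+}m_1$ solves Kummer's equation with parameters $(id_+,1+id)$. The condition $m_1\to1$ as $z\to\infty$ selects Tricomi's function $U$. Since $m_1$ is constant for $X>0$,
$$\Delta(\sigma;Q_0)=z^{id_+}U(id_+,1+id,z),\qquad z=\sigma X_*.$$
The connection formula [DLMF, 13.2.42] gives, as $z\to0$ with $|\arg z|<\pi/2$,
$$\Delta=\frac{\Gamma(-id)}{\Gamma(-id_-)}z^{id_+}+\frac{\Gamma(id)}{\Gamma(id_+)}z^{-id_-}+O(|z|).$$
Recall that $|\Gamma(is)|^2=\pi/(s\sinh\pi s)$. The zeros of the sum of the two leading terms therefore form a geometric sequence, of ratio $e^{-2\pi/d}$, on the ray
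$$e^{-2d\arg z}=\frac{d_+\sinh\pi d_+}{d_-\sinh\pi d_-}.$$
This ray lies in $|\arg z|<\pi/2$ exactly when
$$d_+(1-e^{-2\pi d_+})<d_-(e^{2\pi d_-}-1). \tag{4.5}$$

Now $d_-(d_-+\kappa)=\Lambda^2>30>1+\kappa$. So $d_->1$, and $d_+=\Lambda^2/d_-<31$. Since $e^{2\pi}-1>534$, inequality (4.5) holds.

In the variable $\log z$, the function $z^{id_-}\Delta$ is a nonconstant function of period $2\pi/d$, plus an error tending to zero. By Rouché's theorem, $\Delta(\cdot\,;Q_0)$ has a zero near each sufficiently small term of the sequence. ∎

## 5. The envelope equation

Let $\beta=\omega''(k)/2=1/(6\Omega)$. Choose a real $\mu\in C_c^\infty$, with $\mu(0)=1$, such that
$$\omega(k+\xi)-\Omega-c\xi=\beta\xi^2\mu(\xi)\quad\text{for }|\xi|\le1.$$
Then (2.5) becomes
$$q_t=i\beta\big(\mu(D)q_{yy}+2|q|^2q\big)+\mathcal R, \tag{5.1}$$
where
$$|\mathcal R|=3\,\Big|\Pi(D)\big[\mathcal J(E_3+E_4+E_{\rm loc})-\omega^{-1}(Vv+a^2\theta)\big]+\tfrac3\Omega|\Psi|^2\Psi\Big|.$$

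We do not know that $W$ is concentrated near frequency $k$, so we estimate $\mathcal R$ only against weights that travel with the packet. Call $G(t,y)\ge0$ *admissible* on a block $I$ if $\|G\|_{L^\infty}\lesssim1$, $\|G\|_{L^\infty L^2}\lesssim\varepsilon^{-1}$, and
$$\|G\cdot M(D)W\|_{L^2(I\times\mathbb R)}\lesssim\varepsilon^{-\delta/2}\quad\text{for all multipliers with }|M(\xi)|\le|\xi-k|. \tag{5.2}$$
This class of multipliers is closed under composition with translations.

**Lemma 5.1.** *Let $s=(\varepsilon^2+\partial_y)^{-1}q$. Then $|s|$ is admissible, uniformly over blocks. So is $\mathbf 1_{|y|\le\rho\varepsilon^{-2}}$, for each fixed $\rho$.*

*Proof.* The first two conditions are immediate. We have $|s|=3\varepsilon^{-2}|Z|$, where
$$Z=\frac{\varepsilon^2\,\Pi(D)}{\varepsilon^2+i(D-k)}\,W.$$
Split $Z=Z_1+Z_2$, with $Z_1$ the part at frequencies $|\xi-k|\le\varepsilon$. Split $M=M_1+M_2$, with $M_1$ the part at $|\xi-k|\le2\varepsilon$.

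The multiplier defining $Z_2$ is $O(\varepsilon)$, and so is $M_1$. Using Lemma 2.1 in $L^4L^\infty$ for the first factor and $L^\infty L^2$ for the second,
$$\|Z_2\,M(D)W\|_{L^2_{t,x}}+\|Z_1\,M_1(D)W\|_{L^2_{t,x}}\lesssim|I|^{1/4}\varepsilon^3\le\varepsilon^2.$$

For $Z_1\,M_2(D)W$ we use the bilinear estimate
$$\|e^{-it\omega}f\cdot e^{-it\omega}g\|_{L^2_{t,x}}^2\lesssim\iint\frac{|\hat f(\xi)|^2|\hat g(\eta)|^2}{|\omega'(\xi)-\omega'(\eta)|}\,d\xi\,d\eta.$$
It follows from Plancherel's theorem, because $(\xi,\eta)\mapsto(\xi+\eta,\omega(\xi)+\omega(\eta))$ is at most two-to-one.

On our frequency supports, $|\omega'(\xi)-\omega'(\eta)|\gtrsim\min(1,|\eta-k|)$. So for free waves the product is bounded from $H^1\times H^1$ to $L^2_tL^2_x$. By Sobolev embedding it is also bounded into $L^\infty_tL^2_x$, and hence into $L^p_tL^2_x$ for every $p>2$. Apply Lemma 2.1(2) to each factor in turn, and then Hölder's inequality:
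$$\|Z_1\,M_2(D)W\|_{L^2_{t,x}}\lesssim_p|I|^{1/2-1/p}\varepsilon^2.$$
Taking $p$ close to $2$ proves (5.2) for $|s|$.

For the indicator function, Plancherel's theorem in $t$ gives
$$\|e^{-it\omega}f\|^2_{L^2_tL^2(|y|\le\rho\varepsilon^{-2})}\lesssim\varepsilon^{-2}\int\frac{|\hat f(\xi)|^2}{\min(1,|\xi-k|)}\,d\xi. \tag{5.3}$$
Apply this to $M(D)f$, and pass through $L^p_tL^2$ in the same way. ∎

For admissible $G$, define
$$\|f\|_G=\sup_z\|G\,f(t,\cdot-z)\|_{L^2(I\times\mathbb R)}\lesssim\varepsilon^{-2}\|f\|_{L^\infty L^2}.$$
For any spatial translates of three functions,
$$\iint_{I\times\mathbb R}G\,|f_1f_2f_3|\le\|f_1\|_G\,\|f_2\|_{L^4_{t,x}}\|f_3\|_{L^4_{t,x}}. \tag{5.4}$$
By Lemma 2.1, $\|v\|^2_{L^4_{t,x}}+\|\Psi\|^2_{L^4_{t,x}}\lesssim\varepsilon$ on a block.

**Lemma 5.2.** *If $G$ is admissible on a block $I\subset[T_0,\infty)$, then*
$$\int_I\int_{|y|\le2\varepsilon^{-4+\delta/2}}G\,|\mathcal R|\,dy\,dt\lesssim\varepsilon^{1-\delta/2}.$$

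*Proof.* In this region $x\ge\varepsilon^{-3}$. The localized terms are therefore $O(\varepsilon^6\ell)$ in $L^2$ there, and contribute $O(\varepsilon^4)$. The term $E_4$ contributes $O(\varepsilon^{-1}\|E_4\|_{L^1\mathcal E})=O(\varepsilon)$.

All kernels decay rapidly, so we may replace $K$ by $1$ in $E_3$, with an $L^2$ error $O(\varepsilon^{10}\|v\|_\infty^2)$ in this region. The remaining cubic term is
$$\Pi(D)\Big[-9iB(v_t,v^2)+\omega^{-1}\big(9B_1(v,v^2)+2v^3\big)\Big]. \tag{5.5}$$
It is a finite sum of expressions
$$\int f(x-z_1)\,v(x-z_2)\,v(x-z_3)\,d\mathfrak m(z),\qquad f\in\{v,v_x,v_t\},$$
where $\mathfrak m$ is a finite measure with finite first moments.

For $f=v,v_x,v_t$, let $\varpi(\xi)=1,\ i\xi,\ -i\omega(\xi)$ respectively. By (2.6), $f=\operatorname{Re}\varpi(D)W+O_{L^2}(\varepsilon^2)$. Moreover,
$$|e^{-i\xi z}\varpi(\xi)-e^{-ikz}\varpi(k)\Pi(\xi)|\lesssim\langle z\rangle|\xi-k|.$$
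So (5.2) gives
$$\big\|f(\cdot-z)-\operatorname{Re}\big(e^{-ikz}\varpi(k)\Psi\big)\big\|_G\lesssim\langle z\rangle\varepsilon^{-\delta/2}.$$
Make this replacement in the three factors in turn, starting with $f$. By (5.4), the total error is $O(\varepsilon^{1-\delta/2})$.

What remains at the point $x$ is the value of (5.5) on the plane wave $x'\mapsto\operatorname{Re}(\Psi(x)e^{ik(x'-x)})$. The cutoff $\Pi$ removes the frequencies $-k$ and $\pm3k$.

We have $b(k,0)=\frac1{11}$ and $b(-k,2k)=\frac1{27}$. The coefficients of $|\Psi|^2\Psi$ in $B(v_t,v^2)$, $B_1(v,v^2)$ and $v^3$ are therefore
$$-\frac{i\Omega}8\Big(\frac2{11}-\frac1{27}\Big),\qquad\frac18\Big(-\frac{20}{11}+\frac6{27}\Big),\qquad\frac38.$$
The coefficient in (5.5) is
$$\frac1{8\Omega}\Big(-\frac{216}{11}+4-\frac{180}{11}+2+6\Big)=-\frac3\Omega,$$
which cancels the last term of $\mathcal R$. ∎

**Proof of Theorem 3(a).** Let $\tilde q(\tau,X)=\varepsilon^{-2}q(\tau/(\beta\varepsilon^4),X/\varepsilon^2)$. By (2.6), it differs from the function in the theorem by a term tending weakly to zero. It is bounded in $L^\infty L^2\cap L^4_{\rm loc}L^\infty$.

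At $\tau_0=\beta\varepsilon^4T_0\to0$, Proposition 3.1 gives $\tilde q(\tau_0)\rightharpoonup Q_0$. For $\tau\ge\tau_0$, Lemmas 5.1 and 5.2 give
$$\tilde q_\tau=i\big(\mu(\varepsilon^2D)\tilde q_{XX}+2|\tilde q|^2\tilde q\big)+o_{L^1_{\rm loc}}(1).$$
By Arzelà–Ascoli, a subsequence converges weakly in $L^2$ for every $\tau>0$. The limit is weakly continuous and has initial value $Q_0$.

Interpolate (5.3) with the $L^\infty L^2$ bound and apply Lemma 2.1(2) with $p=4$. On bounded $\tau$-intervals this gives
$$\|\mathbf 1_{|D|>n}\,\tilde q\|_{L^4_\tau L^2(|X|\le\rho)}\lesssim_\rho n^{-1/4}.$$
The part $\mathbf 1_{|D|\le n}\tilde q$ converges pointwise and boundedly. So the convergence is strong in $L^2_{\rm loc}$, and hence in $L^3_{\rm loc}$.

The limit therefore solves NLS and lies in $L^\infty L^2\cap L^4_{\rm loc}L^\infty$. Solutions in this class are unique by the Strichartz estimates, so the limit is $Q$. ∎

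## 6. Persistence of the eigenvalues

We first cut the packet off from the kink. On each block, $\iint|q|^3\lesssim\varepsilon^3|I|^{3/4}\le1$, and $[0,T_1]$ is covered by $O(\varepsilon^{-1+\delta})$ blocks. So there is an integer $1\le j\le\varepsilon^{-1+\delta/2}$ with
$$\int_0^{T_1}\int_{j\le\varepsilon^3|y|\le j+1}|q|^3\,dy\,dt\lesssim\varepsilon^{\delta/2}. \tag{6.1}$$
Choose a smooth $0\le\chi(y)\le1$ equal to $1$ for $\varepsilon^3|y|\le j$ and to $0$ for $\varepsilon^3|y|\ge j+1$, with $|\chi'|\lesssim\varepsilon^3$ and $|\chi''|\lesssim\varepsilon^6$. Put $r=\chi q$.

**Proposition 6.1.** *Uniformly for $\sigma_0$ in compact subsets of the right half-plane,*
$$\sup_{T_0\le t\le T_1}\big|\Delta(\varepsilon^2\sigma_0;r(t))-\Delta(\sigma_0;Q_0)\big|\to0.$$
*Consequently, by Hurwitz's theorem, each zero of $\Delta(\cdot\,;Q_0)$ is within $o(1)$ of a zero of $\Delta(\varepsilon^2\,\cdot\,;r(t))$, for all $t\in[T_0,T_1]$.*

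*Proof.* By duality, $\|\chi f\|_\flat\lesssim\|f\|_\flat$. Also $\|(1-\chi)\varepsilon^2Q_0(\varepsilon^2\cdot)\|_2=o(\varepsilon)$. So Proposition 3.1, (4.4) and scale invariance give the claim at $t=T_0$.

Put $\sigma=\varepsilon^2\sigma_0$. We show that $\Delta(\sigma;r(t))$ varies by $O(\varepsilon^{\delta/2})$ on $[T_0,T_1]$. Its derivative is $d\Delta[r_t]$, and (5.1) gives
$$r_t=i\beta\big(\mu(D)r''+2|r|^2r\big)+i\beta[\chi,\mu(D)\partial^2]q+2i\beta(\chi-\chi^3)|q|^2q+\chi\mathcal R. \tag{6.2}$$

**Step 1: the weight $G=|g_1|+|g_2|$ is admissible.** By (4.1),
$$g_1=-(\sigma+\partial)^{-1}(h\bar r),\qquad g_2=(\sigma-\partial)^{-1}(hr).$$
Since $q=(\varepsilon^2+\partial)s$, we have
$$hr=(h\chi s)'+\big(\varepsilon^2h\chi-(h\chi)'\big)s,$$
and similarly for $h\bar r$ with $\bar s$.

Let $E(y)=e^{-|y|\operatorname{Re}\sigma}$, $s_\chi=|s|\mathbf 1_{\operatorname{supp}\chi}$ and $H=\|G\|_\infty+\|h\|_\infty$. Using $|h'|\le2|r|G$, we obtain
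$$G\lesssim H\,\Big(s_\chi+E*\big[(\varepsilon^2+|r|)\,s_\chi\big]\Big). \tag{6.3}$$
Here $H\lesssim1$ and $E*(\varepsilon^2+|r|)^2\lesssim\varepsilon^2$. By Cauchy–Schwarz,
$$G^2\lesssim|s|^2+\varepsilon^2E*|s|^2.$$
Since $\|\varepsilon^2E\|_1\lesssim1$, Lemma 5.1 and (4.3) show that $G$ is admissible.

**Step 2: the last three terms of (6.2).** By Lemma 5.2, $\chi\mathcal R$ contributes $O(\varepsilon^{1-\delta/2})$ per block. By (6.1), the term with $\chi-\chi^3$ contributes $O(\varepsilon^{\delta/2})$ in total.

For the commutator, transpose it onto $g_1$ and $g_2$. The kernel of $\mu(D)\partial^2$ is a Schwartz function with vanishing first moment. Taylor expansion of $\chi$ therefore bounds the transposed commutator, applied to $g=g_1$ or $g_2$, in $L^2$ by a multiple of
$$\|\chi'\|_\infty\|g'\|_2+\|\chi''\|_\infty\|g\|_2\lesssim\varepsilon^4.$$
As $\|q\|_2\lesssim\varepsilon$, this term contributes $O(\varepsilon)$ per block.

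**Step 3: the main term.** Let $\tilde r=\mu(D)r$. Integrating by parts twice and using (4.1),
$$d\Delta[i\tilde r'']=i\int h\,(\bar r\tilde r'+r\bar{\tilde r}')+i\sigma\int h\,(\bar r\tilde r-r\bar{\tilde r})+i\sigma^2\int(g_1\tilde r+g_2\bar{\tilde r}).$$
Also $d\Delta[2i|r|^2r]=i\int h'|r|^2$.

For real $\nu\in C_c^\infty$, write $\nu'(\xi)=\int e^{-iz\xi}k_\nu(z)\,dz$, and set
$$\mathcal B_\nu(y)=\int_0^1\!\!\int k_\nu(z)\,r(y-wz)\,\overline{r(y+(1-w)z)}\,dz\,dw.$$
The symbol of $\mathcal B_\nu$ is $(\nu(\xi)-\nu(\eta))/(\xi-\eta)$. Hence
$$\bar r\,\nu(D)r-r\,\overline{\nu(D)r}=-i\,\partial_y\mathcal B_\nu.$$
Use this with $\nu=\xi\mu$ and $\nu=\mu$, together with (4.2). We obtain the exact identity
$$
\begin{aligned}
d\Delta\big[i\mu(D)r''+2i|r|^2r\big]={}&-i\int h'\,\big(\mathcal B_{\xi\mu}-|r|^2\big)-\sigma\int h'\,\mathcal B_\mu\\
&+i\sigma^2\int\Big(g_1(\tilde r-r)+g_2\overline{(\tilde r-r)}\Big).
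\end{aligned}
$$
We estimate the three terms on a block, using $|h'|\le2|r|G$ and (5.4).

- We have $\int k_{\xi\mu}=\mu(0)=1$. So $\mathcal B_{\xi\mu}-|r|^2$ is an integral, against a finite measure, of products of a translate of $r$ and a translate of $r'$, one of them conjugated. Since $|q'|=3|(D-k)\Pi(D)W|$, (5.2) gives $\|r'\|_G\lesssim\varepsilon^{-\delta/2}$. The first term contributes $O(\varepsilon^{1-\delta/2})$.
- The second term contributes $O(|\sigma|\,\|r\|_G\,\varepsilon)=O(\varepsilon^2)$.
- Since $\mu(0)=1$, $\tilde r-r$ is the derivative of a function of $L^2$ norm $O(\varepsilon)$. By (4.3), the third term contributes $O(|I|\,|\sigma|^2\varepsilon^2)=O(\varepsilon^2)$.

Summing over $O(\varepsilon^{-1+\delta})$ blocks gives a total variation $O(\varepsilon^{\delta/2})$. ∎

This proves Theorem 3(c).

## 7. Proof of Theorem 1

Let $t\in[\varepsilon^{-4},T_1]$. By Theorem 3(b) and Proposition 6.1, $\Delta(\sigma;r(t))=0$ for some $\sigma$ with $\varepsilon^{-2}\sigma$ in a fixed compact subset of the right half-plane.

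At this $\sigma$, (4.1) gives $|h|\le G$, so $H\le2\|G\|_\infty$. Moreover $H>0$. Otherwise all four products $n_im_j$ would vanish, although $m$ and $n$ are nonzero vectors.

Since $E*(\varepsilon^2+|r|)\lesssim1$, inequality (6.3) gives $H\lesssim H\sup s_\chi$. Hence $\sup s_\chi\gtrsim1$. In terms of the function $Z$ from Lemma 5.1, there is a point $x_0$ with
$$|Z(t,x_0)|\gtrsim\varepsilon^2,\qquad|x_0-ct|\le2\varepsilon^{-4+\delta/2}. \tag{7.1}$$

It remains to bound $Z$ in terms of $u$. We have $Z=\eta*W$, where
$$\eta=\Pi(D)\big(\varepsilon^2e^{(ik-\varepsilon^2)x}\mathbf 1_{x>0}\big).$$
The functions $\eta$, $\eta_1=\omega^{-1}\eta$ and $\eta_1''$ are all $O(\varepsilon^2\langle\varepsilon^2x\rangle^{-10})$. By (2.6) and $|A|\lesssim\varepsilon$,
$$Z=\eta*u+i\,\eta_1*u_t+O(\varepsilon^3).$$

Let $S$ be the supremum of $|u(t',x)|$ over $t\le t'\le t+1$ and $|x-x_0|\le\varepsilon^{-3}$. Then $|\eta*u(t,x_0)|\lesssim S+\varepsilon^3$.

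Put $f(t')=(\eta_1*u)(t',x_0)$. Equation (1.1), with the two spatial derivatives moved onto $\eta_1$, gives $|f|+|f''|\lesssim S+\varepsilon^3$ on $[t,t+1]$. By Taylor's formula the same bound holds for $f'(t)$. Therefore
$$|Z(t,x_0)|\lesssim S+\varepsilon^3.$$
With (7.1), this gives $S\gtrsim\varepsilon^2$. For small $\varepsilon$, the region defining $S$ lies in $|x-ct|\le t/10$. This proves (1.3). The upper bound is Lemma 2.1(1). ∎
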